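\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\e}{\varepsilon}
\newcommand{\bu}{\bar u}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Div}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title[Mean convex entire graphs]{Uniqueness of mean convex entire graphs\\ moving by mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in dimensions $n\le 7$ a locally Lipschitz, mean convex entire graph which is bounded from below has exactly one evolution by mean curvature. Nothing is assumed on the solutions at infinity, and mean convexity may be relaxed to a lower bound on the initial vertical speed. The main ingredient is a convexity estimate with universal constants for mean convex entire graphs. It needs no non-collapsing or curvature assumption, and it is false for $n\ge8$. It also shows that ancient mean convex entire graphs are convex when $n\le7$, so that they satisfy Hamilton's Harnack inequality.
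\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A family of hypersurfaces $M_t\subset\R^{n+1}$ moves by \emph{mean curvature flow} (MCF) if its normal velocity is its mean curvature vector. For \emph{entire graphs} $M_t=\{(x,u(x,t)):x\in\R^n\}$, $n\ge2$, this is the Cauchy problem
\begin{equation}\label{IVP}
\begin{cases}
u_t=Qu:=\Big(\delta^{ij}-\dfrac{D_iuD_ju}{1+|Du|^2}\Big)D_{ij}u, & (x,t)\in\R^n\times(0,T],\\[2mm]
u(x,0)=u_0(x), & x\in\R^n.
\end{cases}
\end{equation}
A solution is always understood to be smooth for $t>0$ and continuous up to $t=0$, with no condition at infinity. We write $v=\sqrt{1+|Du|^2}$ and $\nu=(-Du,1)/v$. The second fundamental form $A=(h_{ij})=(D_{ij}u/v)$ has principal curvatures $\lambda_1\le\dots\le\lambda_n$ and trace $H$, so that $u_t=vH$.

Ecker and Huisken \cite{EH1,EH2} proved the following existence result: \emph{for every locally Lipschitz $u_0$, of whatever growth, \eqref{IVP} has a solution with $T=+\infty$.} Uniqueness has been obtained only under additional structure. It holds in one dimension \cite{BBL2}, for radial data \cite{BChL}, for data which are convex or convex at infinity \cite{BBL1,BCL}, under growth restrictions on the gradient \cite{BBBL}, and among solutions of bounded curvature \cite{CY}. Daskalopoulos and Saez \cite{DS} proved uniqueness for proper graphs (those with $u_0\to+\infty$ at infinity) among solutions which satisfy
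\begin{equation}\label{DScond}
v\,h^i_j\ge-c\,\delta^i_j\qquad\text{for all }t\in(0,T].
\end{equation}
They also treated graphs bounded from below whose gradient is bounded on sublevel sets, and asked whether \eqref{DScond} is preserved by the flow.

For closed hypersurfaces, the standard condition which guarantees uniqueness, even through singularities, is not convexity but \emph{mean convexity} (see \cite{W1}). The proof compares the flow with a time translate of itself, and uses that the two start a positive distance apart. This fails for non-compact hypersurfaces, which can instantly lose an end altogether \cite{BBF}. Our goal is to prove uniqueness for mean convex entire graphs. More generally, we assume only the \emph{trace} of \eqref{DScond}, and only at the \emph{initial time}: for some constant $c\ge0$,
\begin{equation}\label{cond}
\Div\frac{Du_0}{v_0}\ge-\frac c{v_0}\quad\text{in the sense of distributions},\qquad v_0=\sqrt{1+|Du_0|^2}.
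\end{equation}
Mean convexity is the case $c=0$.

\begin{thm}[Uniqueness of mean convex entire graphs]\label{thm-unique}
Let $n\le7$, and let $u_0:\R^n\to\R$ be locally Lipschitz, bounded from below, and satisfy \eqref{cond}. Then for every $T>0$ problem \eqref{IVP} has exactly one solution $u$, and $u_t\ge-c$. Moreover, if $\bu$ is any solution with $\bu(\cdot,0)\le u_0$ (respectively $\bu(\cdot,0)\ge u_0$), then $\bu\le u$ (respectively $\bu\ge u$).
\end{thm}

The proof rests on the following a priori estimate.

\begin{thm}[Universal convexity estimate]\label{thm-convex}
Let $n\le7$ and $\eta>0$. There is a constant $C=C(n,\eta)$ such that every smooth solution of $u_t=Qu$ on $\R^n\times(0,T]$ with $u_t\ge-c$, $c\ge0$, satisfies
\[
\lambda_1\ge-\eta H-C\Big(c+\frac1{\sqrt t}\Big).
\]
\end{thm}

The convexity estimates of Huisken and Sinestrari \cite{HS} and White \cite{W2} concern closed flows, and their constants depend on the initial hypersurface. The local estimate of Haslhofer and Kleiner \cite{HK} assumes non-collapsing. An entire graph, however, may contain arbitrarily thin double sheets, whose edges retract at arbitrarily high speed. Theorem \ref{thm-convex} holds in their presence.

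\begin{cor}[Ancient solutions]\label{cor-ancient}
Let $n\le7$. Every ancient mean convex entire graph moving by mean curvature is convex and satisfies Hamilton's differential Harnack inequality.
\end{cor}

\begin{remark}
\begin{enumerate}[i)]
\item If a solution satisfies \eqref{DScond}, then $vH\ge-nc$, and letting $t\to0$ gives \eqref{cond} with $nc$ in place of $c$. So for $n\le7$ Theorem \ref{thm-unique} contains the two results of \cite{DS} quoted above, and removes all assumptions on the solutions. It also answers the preservation question for the trace of \eqref{DScond}.
\item Condition \eqref{cond} allows arbitrarily fast growth and very non-convex shapes. Let $\rho$ be a smooth proper function whose level sets are regular and mean convex outside a compact set. Then $f(\rho)$ satisfies \eqref{cond} whenever $f'>0$ and $f''/f'$ grows fast enough.
\item Theorem \ref{thm-convex} and Corollary \ref{cor-ancient} fail for every $n\ge8$, because of the entire minimal graphs of \cite{BDG}. We do not know whether the restriction on $n$, or the lower bound on $u_0$, is necessary in Theorem \ref{thm-unique}.
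\item Convexity of mean convex \emph{translators} is due to Spruck and Xiao \cite{SX} for $n=2$, and to Spruck and Sun \cite{SpS} in higher dimensions under uniform two-convexity.
\end{enumerate}
\end{remark}

The paper is organized as follows. In Section \ref{sec-min} we construct a minimal solution which is monotone in time. Section \ref{sec-limit} studies blow-up limits of monotone solutions. It follows the strategy which White \cite{W1} developed for blow-ups of a single closed flow; we need it for sequences of unrelated flows and give full proofs. Theorem \ref{thm-convex} is proved in Section \ref{sec-convex}. The new device there is to weight the defect of convexity by a \emph{positive} power of the regularity scale, which keeps maxima away from flat double sheets. In Section \ref{sec-unique} we deduce a sharper bound for the curvature in the vertical direction, and prove Theorem \ref{thm-unique} by combining the quadratic barrier of \cite{DS} with a change of speed. Section \ref{sec-ancient} contains the proof of Corollary \ref{cor-ancient}.

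\section{The minimal solution}\label{sec-min}

Points of $\R^{n+1}$ are written $X=(x,z)$, and $e_z$ is the vertical unit vector. We pass to a moving frame, replacing $u$ by $u+ct$. The equation becomes
\begin{equation}\label{moving}
u_t=Qu+c,
\end{equation}
and \eqref{cond} says that $u_0$ is a stationary weak subsolution of \eqref{moving}. We set
\[
w=\frac1v=\nu\cdot e_z,\qquad J=\frac{u_t}v=H+cw .
\]

The first lemma holds in all dimensions. It uses a relative area of the kind found in \cite{FHLS,MR}, applied here to the running minimum of the solution.

\begin{lemma}\label{lem-above}
Let $u_0$ be locally Lipschitz and satisfy \eqref{cond}. If $u$ solves \eqref{moving} and $u(\cdot,0)\ge u_0$, then $u(\cdot,t)\ge u_0$ for all $t$.
\end{lemma}

\begin{proof}
Adding an arbitrarily small constant to $u$, we may assume $u(\cdot,0)>u_0$. For a locally Lipschitz function $f$ let $v_f=\sqrt{1+|Df|^2}$, and regard $\nu_f=(-Df,1)/v_f$ as a vector field independent of $z$. Put $\xi=\nu_{u_0}$. Let $0\le\Phi\in C_c^\infty(\R^{n+1})$ and $F=e^{-cz}\Phi$. If $f\le g$ and $\psi$ are locally Lipschitz and $\zeta(x)=\int_f^gF\,dz$, then differentiating $\zeta$ gives
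\begin{equation}\label{ident}
\begin{split}
\int_{f<z<g}e^{-cz}\nabla\Phi\cdot\nu_\psi\,dX={}&\int\frac{c\zeta-D\psi\cdot D\zeta}{v_\psi}\,dx\\
&+\int\big(F(x,g)v_g\nu_g-F(x,f)v_f\nu_f\big)\cdot\nu_\psi\,dx .
\end{split}
\end{equation}
For $f\le u_0$ define
\begin{align*}
E_\Phi(f)&=\int\big(F(x,f)v_f-F(x,u_0)v_0\big)dx+\int_{f<z<u_0}e^{-cz}\nabla\Phi\cdot\xi\,dX,\\
G_\Phi(f)&=\int F(x,f)(1-\nu_f\cdot\xi)\,v_f\,dx .
\end{align*}
By \eqref{cond} and \eqref{ident} with $g=\psi=u_0$, we have $0\le G_\Phi(f)\le E_\Phi(f)$.

Fix $t>0$ and a large $R$. From now on $\Phi$ is supported in $B_{3R}$. Choose $t_0\in(0,t)$ such that $u\ge u_0$ for $|x|\le3R$ up to time $t_0$. Let $\tau=(t-t_0)/N$, $t_k=t_0+k\tau$, and
\[
f_0=u_0,\qquad f_k=\min\big(f_{k-1},u(\cdot,t_k)\big),\qquad d_k=f_{k-1}-f_k .
\]
The constants in $O(\cdot)$ below may depend on $R$ but not on $N$. Where $d_k>0$ and $|x|\le 3R$ we have $f_k=u(\cdot,t_k)$ and $d_k\le u(\cdot,t_{k-1})-u(\cdot,t_k)$. Hence at those points $d_k=O(\tau)$ and
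\[
J_k:=J(\cdot,t_k)\le-\frac{d_k}{\tau v_{f_k}}+O(\tau).
\]
Apply \eqref{ident} with $f=f_k$, $g=f_{k-1}$, $\psi=u(\cdot,t_k)$. The first integral on the right equals $\int J_k\zeta\,dx$, and we obtain
\begin{equation}\label{step}
E_\Phi(f_k)-E_\Phi(f_{k-1})\le\int_{f_k<z<f_{k-1}}e^{-cz}\big(\Phi J_k+\nabla\Phi\cdot(\xi-\nu_{f_k})\big)\,dX .
\end{equation}

We use this twice. First, summing \eqref{step} for a standard cut-off function equal to $1$ on $B_{2R}$ gives $G_\Phi(f_k)\le C_nR^{n+1}e^{3cR}+O(\tau)$ for that function.

Second, take $\Phi=\phi^2$ with $\phi=\chi e^{-L\sqrt{1+|X|^2}}$, where $L=2c+1$ and $\chi$ is a cut-off between $B_R$ and $B_{2R}$. Since $|\xi-\nu|^2=2(1-\xi\cdot\nu)$, Young's inequality turns \eqref{step} into
\[
E_{\phi^2}(f_k)-E_{\phi^2}(f_{k-1})+\mathcal D_k\le4\tau\,G_{|\nabla\phi|^2}(f_k)+O(\tau^2),
\]
where $\mathcal D_k=\frac1{2\tau}\int F(x,f_k)\,d_k^2\,v_{f_k}^{-1}\,dx$. Now $|\nabla\phi|^2\le2L^2\phi^2+2e^{-2LR}\mathbf 1_{B_{2R}}$. By the first bound,
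\[
G_{|\nabla\phi|^2}(f_k)\le2L^2E_{\phi^2}(f_k)+\beta_R+O(\tau),\qquad\beta_R=C_nR^{n+1}e^{-2R}.
\]
Gronwall's inequality yields $\sum_k\mathcal D_k\le C\beta_R+O(\tau)$, with $C=C(c,t)$.

Finally fix a ball $B\subset\R^n$. On $B$ the functions $d_k$ vanish until a positive time which is independent of $R$. Hence $F(x,f_k)/v_{f_k}$ is bounded below on $B\cap\{d_k>0\}$, uniformly for large $R$. By the Cauchy--Schwarz inequality,
\[
\int_B\big(u_0-u(\cdot,t)\big)_+dx\le\sum_k\int_Bd_k\,dx\le C\big(\beta_R+O(\tau)\big)^{1/2},
\]
with $C$ independent of $R$. Let $N\to\infty$ and then $R\to\infty$.
\end{proof}

\begin{prop}\label{prop-min}
Let $u_0$ be locally Lipschitz and satisfy \eqref{cond}. Then \eqref{moving} has a solution $u$ on $\R^n\times[0,\infty)$ with $u(\cdot,0)=u_0$ and $u_t\ge0$, such that $u\le\bu$ for every solution $\bu$ with $\bu(\cdot,0)\ge u_0$.
\end{prop}

\begin{proof}
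Let $u^R$ solve \eqref{moving} in $B_R\times(0,\infty)$ with $u^R=u_0$ on the parabolic boundary. For smooth data this problem is classical, since balls are mean convex \cite[Chapter XII]{Li}. Continuous data are reached by uniform approximation and the interior estimates of \cite{EH2,ES,CM}.

A Lipschitz weak subsolution is a viscosity subsolution, so $u^R\ge u_0$. By the comparison principle, $u^R$ is then non-decreasing in $t$ and in $R$. By Lemma \ref{lem-above}, $u^R\le\bu$ for every $\bu$ as in the statement, and in particular for the Ecker--Huisken solution starting at $u_0$. The interior estimates show that $u=\lim_{R\to\infty}u^R$ has the required properties.
\end{proof}

\section{Limit flows}\label{sec-limit}

From now on $2\le n\le7$.

\begin{defn}
A \emph{$c$-flow} is a smooth entire solution of \eqref{moving} with $u_t\ge0$. We denote its graph by $M_t$ and its closed epigraph by $K_t$. For $p=(X,t)$ with $X\in M_t$, let $P(p,\rho)=B_\rho(X)\times(t-\rho^2,t]$. The \emph{regularity scale} $r(p)$ is the supremum of those $\rho$ for which the flow is defined on $(t-\rho^2,t]$ and $|A|\le1/\rho$ in $P(p,\rho)$.
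\end{defn}

Note that $r(q)\ge r(p)-\rho$ for $q\in P(p,\rho)$. The sets $K_t$ decrease in time, and $M_t-cte_z$ moves by MCF. A parabolic dilation by $\lambda$ turns a $c$-flow into a $c/\lambda$-flow.

Extend $\nu$ independently of $z$. Then $\Div(e^{-cz}\nu)=-e^{-cz}J\le0$. For any bounded open set $G$ with Lipschitz boundary, the divergence theorem on $G\setminus K_t$ gives
\begin{equation}\label{calib}
\int_{M_t\cap G}e^{-cz}\,d\cH^n\le\int_{\partial G\setminus\operatorname{int}K_t}e^{-cz}\,d\cH^n .
\end{equation}

Consider $c_i$-flows $M^i_t$ on $[-T_i,T_i]$, with $c_i\to0$ and $T_i\to\infty$. By \eqref{calib} and the compactness theorem of \cite{Il}, a subsequence converges to an integral Brakke flow $\mu_t$, $t\in\R$, with $\mu_t(B_R(X))\le C_nR^n$. Let $\cM\subset\R^{n+1}\times\R$ be its support, with time slices $\cM_t$. By Huisken's monotonicity formula \cite{Hu}, $\cM$ is the local Hausdorff limit of the space-time tracks, and
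\begin{equation}\label{clear}
\mu_{t-\rho^2}\big(B_{C_n\rho}(X)\big)\ge\rho^n/C_n\qquad\text{for all }(X,t)\in\cM,\ \rho>0 .
\end{equation}
In particular each $\cM_t$ has locally finite $\cH^n$-measure.

After passing to a further subsequence, each component of the complement of $\cM$ is locally eventually inside the epigraphs or locally eventually outside them. Let $U_t$ be the time slice of the union of the components of the second kind, and let $K_t=\R^{n+1}\setminus U_t$. We call $(\mu_t,K_t)$ a \emph{limit flow}, and we put $K_\infty=\bigcap_tK_t$. By a diagonal argument, translates, dilates and limits of limit flows are limit flows. They have the following properties.

\begin{enumerate}[(a)]
\item $K_t$ is closed and decreases in $t$. Also $K_t+se_z\subset K_t$ for $s\ge0$, and $\partial K_t\subset\cM_t\subset K_t$.
\item If $G$ is a bounded Lipschitz domain with $\cH^n(\partial G\cap\cM_t)=0$, then $\mu_t(G)\le\cH^n(\partial G\cap U_t)$. This is the limit of \eqref{calib}.
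\item Near a point of Gaussian density one the convergence is smooth and of multiplicity one, by the local regularity theorem \cite{W3}. There $\cM_t$ has $U_t$ on one side and the interior of $K_t$ on the other.
\end{enumerate}

We shall use the regularity and compactness theorem of Wickramasekera \cite[Theorem 3.1]{Wi}, in the following form. \emph{Consider the stationary integral $n$-varifolds in $\R^{n+1}$ whose regular part is stable and which have no classical singularity. (At a classical singularity the support consists of three or more $C^{1,\alpha}$ hypersurfaces with boundary, meeting only along their common boundary.) Such a varifold has empty singular set if $n\le6$, and discrete singular set if $n=7$. Under local mass bounds the class is compact, and the convergence is smooth away from the singular set of the limit.}

\begin{lemma}\label{lem-static}
If a limit flow has $K_t=K\ne\emptyset$ for all $t$, then $K$ contains a hyperplane.
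\end{lemma}

\begin{proof}
We may assume that $U=\R^{n+1}\setminus K$ is not empty. By (b), $\mu_t$ vanishes on the interior of $K$. So $\cM_t=\partial K$, and by \eqref{clear} $\spt\mu_t=\partial K$ for every $t$. In a bounded region of space-time, $\iint J$ is the volume swept out by $M^i_t$, which tends to zero. Hence $\iint|H|\to0$ locally, and for almost every $t$ the measure $\mu_t$ is that of a stationary integral varifold $V$. Fix such a time.

At a point of $\reg V$ let $\theta$ be the multiplicity, and let $k\in\{1,2\}$ be the number of sides which belong to $U$. If $\theta=1$, then the Gaussian density at that point is one at later times, and $k=1$ by (c). Thus $\theta\ge k$.

\emph{Stability.} Let $D$ be a smooth connected domain compactly contained in $\reg V$, and let $\zeta>0$ be the first Dirichlet eigenfunction of the Jacobi operator on $D$. Apply (b) to the set of points at normal distance less than $s\zeta$ from $D$:
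\[
\theta\,\cH^n(D)\le k\Big(\cH^n(D)+\frac{s^2}2\int_D\big(|\nabla\zeta|^2-|A|^2\zeta^2\big)\Big)+O(s^3).
\]
Since $\theta\ge k$, the first eigenvalue is non-negative.

\emph{Classical singularities.} At such a point, the Hopf lemma and stationarity show that the tangent half-planes bound wedges whose angles lie in $(0,\pi)$. Let $m\ge1$ be the number of wedges which belong to $U$. The multiplicities of the sheets add up to at least $2m$. Consider the product of an $(n-1)$-dimensional ball of radius $L$ in the common boundary of the half-planes with the polygon whose vertices lie on them at distance one from that boundary. Applying (b) to small dilates of this set gives
\[
2m\le\sum_{\text{wedges in }U}(\text{length of the corresponding side})+O(1/L).
\]
Each side has length less than $2$, so this is impossible for large $L$.

Wickramasekera's theorem therefore applies to $V$. Let $\mathbf C$ be a tangent cone of $V$, at a point or at infinity. If $n\le6$, then $\mathbf C$ is smooth, and so it is supported on a hyperplane. If $n=7$, its link $\Sigma$ is smooth, hence connected. By (a), the function $w=\nu\cdot e_z$ has a sign on each component of $\reg V$ with $k=1$, and vanishes on each component with $k=2$. By smooth convergence, we may take $w\ge0$ on $\Sigma$. Since $\Delta_\Sigma w+|A|^2w=0$, we have $\int_\Sigma|A|^2w=0$. So either $w>0$ and $A=0$, or $w=0$. In the second case $\mathbf C$ is invariant under vertical translations, hence smooth at the origin. In both cases it is supported on a hyperplane.

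It follows that $V$ is smooth, and that its blow-downs converge smoothly on compact sets to a hyperplane. Hence $A=0$, and $\partial K$ is a union of hyperplanes.
\end{proof}

\begin{lemma}\label{lem-shrinker}
Suppose that a limit flow is self-similar for $t<0$ and that $K_t$ contains a hyperplane $\Pi\ni0$ for all $t$. Then for $t<0$ we have $\mu_t=\theta\,\cH^n|_\Pi$, where the integer $\theta$ is at most the number of sides of $\Pi$ which belong to $U_t$.
\end{lemma}

\begin{proof}
After scaling we may work with $\mu=\mu_{-1}$, an integral varifold with $\vec H=-X^\perp/2$ and $\spt\mu=\cM_{-1}$. Its density $\theta$ equals the Gaussian density of the flow at time $-1$. Use coordinates $(x',y)$ with $\Pi=\{y=0\}$, and let $\nu_y$ be the $y$-component of the unit normal. Put $\zeta=(R^2-|x'|^2)_+$ and $G_\sigma=\{|y|<\sigma\zeta(x')\}$. For all but countably many $\sigma$, (b) applies to $G_\sigma$.

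Let $k(x')$ be the number of endpoints of the segment of $G_\sigma$ over $x'$ which lie in $U_{-1}$. We claim that for almost every $x'$ the open segment meets $\spt\mu$ at least $k(x')$ times, counted with multiplicity. Since $(x',0)\in K_{-1}$, this is clear unless $k(x')=2$ and $(x',0)$ is the only intersection. In that case both open half-segments lie in $U_{-1}$. By (c), either $\theta(x',0)>1$ or the segment is tangent to the support. Tangencies and points of non-integer density project to a null set, which proves the claim.

By (b) and the area formula,
\[
\mu(G_\sigma)\le\int k\sqrt{1+\sigma^2|D\zeta|^2}\,dx'\le\int_{G_\sigma}|\nu_y|\,d\mu+C_R\sigma^2 .
\]
The tangential gradient satisfies $|\nabla y|^2\le2(1-|\nu_y|)$. Hence for every $R$,
\begin{equation}\label{tilt}
\int_{B_R\cap\{|y|<\sigma\}}|\nabla y|^2\,d\mu=O(\sigma^2)\qquad\text{as }\sigma\to0 .
\end{equation}

For compactly supported vector fields $Z$ we have $\int(\Div_\mu Z-\frac12X\cdot Z)e^{-|X|^2/4}d\mu=0$. Take $Z=\chi\,g(y/\sigma)e_y$, where $\chi\ge0$ is a cut-off function and $g$ is smooth, odd, non-decreasing and equal to $1$ on $[1,\infty)$. By \eqref{tilt} the term containing $g'$ is $O(\sigma)$. Letting $\sigma\to0$ and then $\chi\to1$, we find $\int|y|e^{-|X|^2/4}d\mu=0$. So $\mu$ is a multiple of $\Pi$ by the constancy theorem. The bound on $\theta$ follows from (b), applied to thin cylinders around $\Pi$.
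\end{proof}

\begin{prop}\label{prop-bernstein}
Let a limit flow have $K_\infty\ne\emptyset$ and $\cM\ne\emptyset$. Then it is static. Either it consists of one or two parallel hyperplanes of multiplicity one, or $K_t$ is a single hyperplane, which has multiplicity two.
\end{prop}

\begin{proof}
Translating the flow by times which tend to infinity, we obtain a limit flow whose sets are all equal to $K_\infty$. By Lemma \ref{lem-static} there is a hyperplane $\Pi\subset K_\infty$, and we put the origin on it. Lemma \ref{lem-shrinker} applies to the tangent flows at $-\infty$ and at the points of $\Pi\times\R$. In particular the Gaussian density at $-\infty$ is some $\Theta\in\{1,2\}$, and it bounds all Gaussian density ratios.

By (b), $U_t\neq\emptyset$ for large $t$, so that $\cM_t\ne\emptyset$ for large $t$. Fix such a time $t_0$. It is enough to prove the statement for $t<t_0$.

Suppose that some point of $\Pi\times\{t_0\}$ has density two. Then equality holds in the monotonicity formula, so the flow is self-similar about that point. By Lemma \ref{lem-shrinker} it is $\Pi$ with multiplicity two for $t<t_0$, and $K_t=\Pi$.

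Otherwise all points of $\Pi\cap\cM_{t_0}$ have density one and tangent plane $\Pi$. Near each of them the flow is smooth, and it lies on one side of $\Pi$ because $\Pi\subset K_t$. By the strong maximum principle, $\Pi\cap\cM_{t_0}$ is open in $\Pi$, and so it is empty or all of $\Pi$. In the first case let $\Pi'=\Pi$. In the second, let $\Pi'$ be the graph of a small continuous function over $\Pi$, on the side where $K_{t_0}$ lies. In both cases $\Pi'\subset K_{t_0}\setminus\cM_{t_0}$.

Since the approximating sets $K^i_t$ decrease in time, $\Pi'$ is disjoint from $\cM_t$ for all $t\le t_0$. So for $t<t_0$ the flow is the sum of two integral Brakke flows, one on each side of $\Pi'$. If one of them vanishes identically, then $K_t$ contains a half-space for $t<t_0$, and $\Theta=1$ by Lemma \ref{lem-shrinker}. If neither does, each has density one at $-\infty$, because $\Theta\le2$. Thus every non-zero summand has density one at $-\infty$. By the monotonicity formula it is a static hyperplane of multiplicity one, and by (c) it cannot vanish before time $t_0$.
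\end{proof}

To handle multiplicity two we need a version of the expanding hole theorem of \cite{W1}.

\begin{lemma}\label{lem-hole}
There is $\delta_0=\delta_0(n)>0$ with the following property. Let a $c$-flow be defined on $[t-\rho^2/\delta_0,t+\rho^2/\delta_0]$, with $c\rho\le\delta_0$. Suppose that $K_t\cap B_{4\rho}(X)$ lies within distance $\delta_0\rho$ of a hyperplane through $X$, and that $K_t\cap B_\rho(X)=\emptyset$. Then $K_{t+\rho^2}\cap B_{2\rho}(X)=\emptyset$.
\end{lemma}

\begin{proof}
If not, rescaled counterexamples converge to a limit flow such that $\cM_1$ meets $\overline B_2$, while $\cM_s\cap B_4\subset\Pi\setminus B_1$ for $s>0$, for some hyperplane $\Pi\ni0$. For almost every $s>0$, the mean curvature of $\mu_s$ in $B_4$ is tangent to $\Pi$, because the support lies in $\Pi$. It is also normal to $\Pi$, by Brakke's perpendicularity theorem \cite{Br}. So $\mu_s$ is stationary in $B_4$, and it vanishes there by the constancy theorem. This contradicts $\cM_1\cap\overline B_2\ne\emptyset$.
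\end{proof}

\begin{prop}\label{prop-smooth}
If the flows $M^i_t$ converge to a limit flow with $K_\infty\ne\emptyset$, then $|A|\to0$ uniformly on compact subsets of space-time.
\end{prop}

\begin{proof}
By Proposition \ref{prop-bernstein} and (c), we may assume that $K_t$ is a hyperplane $\Pi$. By the interior estimates of \cite{EH2}, it suffices to show that $r$ is locally bounded away from zero. Suppose it is not. By the usual point selection, we find along a subsequence bounded points $p_i=(X_i,t_i)$ such that $r_i=r(p_i)\to0$ and $r\ge r_i/2$ on the part of the flow in $P(p_i,4r_i)$.

Call a radius $\rho\le1$ \emph{thick} if $K^i_{t_i}\cap B_\rho(X_i)$ does not lie within distance $\delta_0\rho/4$ of any hyperplane through $X_i$. Very small radii are thick. The supremum $\rho_i$ of the thick radii tends to zero, because $K^i_t\to\Pi$. Put $s_i=\max(r_i,\rho_i)$.

We claim that for each $T>0$ and all large $i$, the set $K^i_{t_i+Ts_i^2}$ meets $B_{s_i}(X_i)$. Suppose not. Since the sets $K^i_t$ decrease, we can apply Lemma \ref{lem-hole} successively with $\rho=s_i,2s_i,4s_i,\dots$, as long as $\rho\le1/4$. This gives $K^i_{t_i+1}\cap B_{1/4}(X_i)=\emptyset$, which contradicts $K^i_t\to\Pi$.

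Now rescale by $1/s_i$ about $p_i$ and pass to a limit flow. By the claim it has $K_\infty\ne\emptyset$, so Proposition \ref{prop-bernstein} applies to it. After passing to a subsequence there are two cases.

If $s_i=r_i$, the rescaled flows have bounded curvature in $P(0,4)$ and converge to hyperplanes. Hence $|A|\to0$ in $P(0,2)$, although the regularity scale at the origin is $1$.

If $s_i=\rho_i$, there is a thick radius in $[1/2,1]$ after rescaling, so the limit set $K_0$ is not a hyperplane. The limit then has multiplicity one, and (c) gives $r_i/\rho_i\to\infty$. This contradicts $\rho_i\ge r_i$.
\end{proof}

The next statement is the only result of this section which is used later.

\begin{cor}\label{cor-slow}
There is $\delta_1=\delta_1(n)>0$ with the following property. Let a $c$-flow be defined on $[t-s,t+s]$, with $c\sqrt s\le1$, and let $X\in M_t$. If $\dist(X,K_{t+s})\le\delta_1\sqrt s$, then $r(X,t)\ge\delta_1\sqrt s$.
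\end{cor}

\begin{proof}
Take counterexamples with $\delta_1\to0$, and rescale them about $(X,t)$ so that $\delta_1\sqrt s=1$. A subsequence converges to a limit flow with $K_\infty\cap\overline B_1\ne\emptyset$. By Proposition \ref{prop-smooth} the regularity scale at the origin tends to infinity, whereas it is less than $1$.
\end{proof}

\section{The convexity estimate - Theorem \ref{thm-convex}}\label{sec-convex}

On a $c$-flow let $\Box=\frac d{dt}-\Delta$, where the time derivative is taken along the \emph{trajectories} with velocity $H\nu+ce_z$. Their speed is at most $J+2c$. The standard evolution equations are
\[
\Box w=|A|^2w,\qquad\Box J=|A|^2J,\qquad\Box h=|A|^2h,
\]
the last one in an evolving orthonormal frame. Consequently, for $\eta>0$ the function
\[
\varphi_\eta=(-\lambda_1-\eta J)_+
\]
satisfies $\Box\varphi_\eta\le|A|^2\varphi_\eta$ in the viscosity sense. Also $\varphi_\eta\le|A|\le1/r$.

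The following Liouville-type lemma will be applied twice.

\begin{lemma}\label{lem-liouville}
Let $M^i_t$ be $c_i$-flows on $[-T_i,0]$, where $c_i\to0$ and $T_i\to\infty$. Assume that they pass through $o=(0,0)$, with $r(o)=1$ and $J(o)\to0$. Let $\psi_i\ge0$ be continuous functions on the flows, and let $C$ be a constant. Assume that on every compact subset of $\R^{n+1}\times(-\infty,0]$, for large $i$,
\[
\psi_i\le Cr^{-1/2},\qquad\Box\psi_i\le|A|^2\psi_i+o(1)\,r^{-3/2},
\]
the second inequality in the viscosity sense. Then $\psi_i(o)\to0$.
\end{lemma}

\begin{proof}
Call a uniformly bounded sequence of sets $S_i\subset M^i_s$ \emph{quiet at time $s$} if $\sup_{S_i}J\to0$ and $r\ge\rho$ on $S_i$ for some $\rho>0$ and all large $i$. Near points of $S_i$ the flows subconverge smoothly to mean convex flows. The strong maximum principle for $H$ therefore gives the following, with some $\kappa=\kappa(n)>0$:

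\smallskip
$(*)$ \emph{Along the trajectories through the intrinsic $\kappa\rho$-neighborhood of $S_i$, for times in $[s-\kappa^2\rho^2,s]$, we have $r\ge\rho/2$, and $J\to0$ uniformly.}
\smallskip

Follow the trajectories through $S_i$ backwards in time. If $J\to0$ along them on $[t,s]$, then their displacement tends to zero, and Corollary \ref{cor-slow} gives $r\ge\delta_1\sqrt{s-t}$ at time $t$. By $(*)$, we can then extend the interval backwards by $\kappa^2\delta_1^2(s-t)$. So the trajectories are quiet at every time $t<s$, with
\begin{equation}\label{rlarge}
r\ge\delta_1\sqrt{s-t}\qquad\text{for large }i .
\end{equation}
Since $Hh\to0$ along them, the induced metric changes by a factor $1+o(1)$ on bounded time intervals.

Consider intrinsic balls centered on the trajectory through $o$. If the ball of radius $R\ge0$ is quiet at time $s$, then by \eqref{rlarge} and $(*)$ the ball of radius $R+\frac12\kappa\delta_1\sqrt\sigma$ is quiet at time $s-\sigma$. Start with $R=0$ at time $0$, and take $k$ steps with $\sigma=|t|/k$. The ball of radius $\frac12\kappa\delta_1\sqrt{k|t|}$ is then quiet at time $t$. As $k$ is arbitrary, every ball is quiet at every negative time. By \eqref{rlarge} with $s=t/2$, on each ball we have $r\ge\delta_1\sqrt{|t|/2}$ at time $t$, for large $i$.

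So for $t<0$ the pointed flows subconverge smoothly to a complete static minimal hypersurface with $|A|\le C'|t|^{-1/2}$ for all $t<0$. This is a hyperplane. The upper relaxed limit $\bar\psi$ of the $\psi_i$ is a subsolution of the heat equation on $\R^n\times(-\infty,0)$, with $0\le\bar\psi\le C'|t|^{-1/4}$. By the maximum principle $\bar\psi=0$.

Finally consider the neighborhood of $o$ given by $(*)$, which reaches up to time $0$. There $\psi_i\le C'$ and $\Box\psi_i\le C'$, and $\psi_i\to0$ uniformly at each time $-\tau<0$. Comparing $\psi_i$ on $[-\tau,0]$ with $o(1)+C_1|X|^2+C_2(t+\tau)$, where $C_1,C_2$ do not depend on $\tau$, we get $\limsup\psi_i(o)\le C_2\tau$. Let $\tau\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-convex}]
It suffices to show that $\varphi_\eta\le C(n,\eta)$ at time $3$ for all $c$-flows on $[0,3]$ with $c\le1$. Indeed, we can then rescale the interval $[t-3\rho^2,t]$, where $\rho=\min(\sqrt t/2,1/c)$, and use $J\le H+c$.

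For $X_0\in\R^{n+1}$ and $t_1\in[2,3]$ let
\[
D=\overline B_1(X_0)\times[t_1-1,t_1],\qquad\omega=\min\big(1-|X-X_0|,\ t-t_1+1\big).
\]

\smallskip
\emph{Step 1. For every $\eta>0$ we have $\omega\,\varphi_\eta^2\,r\le C(n,\eta)$ on $D$, for all such flows and all $X_0$, $t_1$.}

Suppose that this fails for some $\eta$, and let $\eta_*\in(0,\infty]$ be the supremum of the values for which it fails. Choose $\eta_i\to\eta_*$, flows, and points $p_i\in D$ at which $\omega\varphi_{\eta_i}^2r$ is at least $i$ and at least half of its supremum on $D$. Since $\varphi_{\eta_i}\le1/r$, we have $\omega(p_i)/r(p_i)\ge i$.

Rescale so that $p_i=o$ and $r(o)=1$. On compact subsets of $\R^{n+1}\times(-\infty,0]$ we have $\omega/\omega(p_i)\to1$. So $\psi_i=\varphi_{\eta_i}/\varphi_{\eta_i}(o)$ satisfies $\psi_i\le2r^{-1/2}$ there, and $\psi_i(o)=1$. By Lemma \ref{lem-liouville}, $J(o)$ is bounded away from zero for large $i$. As $\eta_iJ(o)\le|A|(o)\le1$, it follows that $\eta_*<\infty$.

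In a backward neighborhood of $o$, the flows subconverge smoothly to an MCF with $H>0$ and with $\lambda_1\le-\eta_*H$ at $o$. For each $\eta>\eta_*$ the estimate of Step 1 does hold. After rescaling it reads $\varphi_\eta^2r\le C\,r(p_i)/\omega(p_i)\to0$. Thus on the limit the tensor $S=h+\eta_*Hg$ is non-negative, has a null vector at $o$, and solves $\Box S=|A|^2S$.

We conclude as in \cite{W2}. By Hamilton's strong maximum principle \cite[Lemma 8.2]{Ha1}, at some earlier time the kernel of $S$ is a non-trivial parallel distribution. It is the eigenspace of $\lambda_1=-\eta_*H<0$, and so it is orthogonal to the eigenspace of $\lambda_n>0$. The sectional curvature between these eigenspaces must then vanish. But it equals $\lambda_1\lambda_n<0$, a contradiction.

\smallskip
\emph{Step 2. Removing the weight $r$.} Fix $\eta$ and write $\varphi=\varphi_\eta$. By Step 1, $\varphi_{\eta/2}\le Cr^{-1/2}$ for $t\in[2,3]$. Where $\varphi>0$ we have $\eta J\le-\lambda_1\le2\varphi_{\eta/2}$, and $|A|\le C_n(J-\lambda_1)$. Hence
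\begin{equation}\label{subcrit}
|A|+J\le Cr^{-1/2}\qquad\text{on }\{\varphi>0\}\cap\{2\le t\le3\}.
\end{equation}

Suppose that $\varphi(X_0,3)\to\infty$ along a sequence of flows, and take $t_1=3$. On each flow $r$ has a positive lower bound in $D$. So we can choose $p_i\in D$ at which
\[
\varphi+r^{1/4}-\omega^{-3}
\]
is within $r_i^{1/4}/i$ of its supremum on $D$, where $r_i=r(p_i)$. Put $L_i=\varphi(p_i)$. Then $L_i\to\infty$ and $\omega(p_i)^{-3}\le L_i$ for large $i$, while $r_i\le CL_i^{-2}$ by \eqref{subcrit}. For fixed $R$, the oscillation of $\omega^{-3}$ on $P(p_i,Rr_i)$ is at most
\[
C_R\,\omega(p_i)^{-4}r_i\le C_R\,L_i^{4/3-3/2}\,r_i^{1/4}=o(r_i^{1/4}).
\]
Therefore on this set the function
\[
\psi_i=\Big(1+\frac{\varphi-L_i}{r_i^{1/4}}\Big)_+
\]
satisfies $\psi_i\le\big(3-(r/r_i)^{1/4}\big)_+\le27\,(r/r_i)^{-1/2}$. Where $\psi_i>0$ we have $\varphi>0$, and \eqref{subcrit} gives
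\[
r_i^2\,\Box\psi_i\le r_i^{7/4}|A|^2\varphi\le Cr_i^{1/4}(r/r_i)^{-3/2}.
\]
Moreover $r_iJ(p_i)\le Cr_i^{1/2}\to0$. After rescaling by $1/r_i$, Lemma \ref{lem-liouville} gives $\psi_i(p_i)\to0$. Since $\psi_i(p_i)=1$, this is a contradiction.
\end{proof}

\section{Uniqueness - Theorem \ref{thm-unique}}\label{sec-unique}

In this section $u\ge1$ is a $c$-flow on $(0,\infty)$. We fix $0<\delta<T'$ and $\eta\in(0,1)$. Constants $C$ may depend on $n,c,\delta,T',\eta$.

The first lemma is the gradient estimate of \cite{ES,CM}. We include the proof to show that only a lower bound on $u$ is needed.

\begin{lemma}\label{lem-grad}
For $t\in[\delta,T']$ we have $\log v\le Cu^2$. For every $Z$, the derivatives $Du$ and $D^2u$ are bounded on $\{u\le Z\}\cap\{\delta\le t\le T'\}$.
\end{lemma}

\begin{proof}
Return to the original frame, move the origin of time to $\delta/2$, and add a constant so that the height satisfies $z\ge\sqrt{2T'}$. Let $R^2=1+2nT'$, $\chi=R^2-|x-x_0|^2-2nt$ and $\phi=e^{-z^2/t}$. Then $\Box\chi\le0$, and $|\langle\nabla z,\nabla\chi\rangle|\le2R/v$ where $\chi>0$. Since $\Box z=0$ and $|\nabla z|^2=1-v^{-2}$, we have $\Box\phi\le-\phi z^2/t^2$ where $v\ge2$.

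The function $v\phi\chi_+$ tends to zero as $t\to0$. Because $\Box v=-|A|^2v-2|\nabla v|^2/v$, at its maximum we have $\Box(\phi\chi)\ge0$. If $v\ge2$ at that point, then
\[
0\le\Box(\phi\chi)\le\phi\Big(-\frac{\chi z^2}{t^2}+\frac{8Rz}{tv}\Big),
\]
so that $\chi v\le8Rt/z\le C$. Thus $v\phi\chi_+\le C$ everywhere. Evaluating at $x_0$ proves the first assertion.

Suppose $u(x,t)\le Z$. The gradient bound, used with $\delta/2$ in place of $\delta$, and the inequality $u_t\ge0$ show that $u\le Z+1$ and that $Du$ is bounded on a backward parabolic neighborhood of $(x,t)$ of uniform size. Interior estimates then bound $D^2u$.
\end{proof}

In the vertical direction, the additive constant in Theorem \ref{thm-convex} can be replaced by a term which is small where the graph is steep. This is the key to uniqueness.

\begin{prop}\label{prop-vertical}
Let $t\in[\delta,T']$ and let $e\in\R^n$ be a unit vector. Assume either that $|Du|\le2$, or that $|Du|\ge1/2$ and $e=Du/|Du|$. Then
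\begin{equation}\label{vertical}
-\frac{u_{ee}}{v^2}\le\eta\,u_t+Cu .
\end{equation}
\end{prop}

\begin{proof}
Put $\eta'=\eta/15$. By Theorem \ref{thm-convex}, for $t\ge\delta/2$,
\begin{equation}\label{CE}
\lambda_1\ge-\eta'J-C,\qquad|A|\le C_nJ+C .
\end{equation}
The first inequality gives $-u_{ee}/v^2\le\eta'u_t+Cv$ for every unit vector $e$. This settles the case $|Du|\le2$.

For the other case we estimate
\[
Y=\langle\nabla w,\nabla z\rangle=-h(\nabla z,\nabla z),
\]
using the function $w\log(1/w)$ as in Hamilton's gradient estimate \cite{Ha2}. Let $N=\sqrt{1+|A|^2}$ and $W=w(1-\log w)>0$. From $\nabla^2z=wh$, the Codazzi equations and the Bochner formula we obtain
\begin{align*}
\Box Y&=|A|^2Y+2w\langle\nabla|A|^2,\nabla z\rangle+2w^2\operatorname{tr}h^3+2h^2(\nabla w,\nabla z),\\
\Box N&\le\frac{|A|^4}N-\frac{|\nabla A|^2}{N^3},\qquad\qquad\Box W\ge\frac{|\nabla w|^2}w .
\end{align*}
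By \eqref{CE} there is $\theta_0\in(0,1]$ such that $Y+\theta wN\le2\eta'J+C$ for all $\theta\in(0,\theta_0]$. With $s=t-\delta/2$ and a constant $C_1$ to be chosen, consider
\[
F=s\,\big(Y+\theta wN-3\eta'J\big)-C_1\Big(\theta W+\frac{sw}\theta\Big),\qquad\delta/2\le t\le T'.
\]
This function is negative for $s=0$ and is bounded from above.

Wherever $F>0$ we have $\eta'J\le C$, and so $|A|\le C$, with constants independent of $\theta$ and $C_1$. At such points
\[
\Box Y\le C\big(|\nabla w|+w|\nabla A|+w\big),\qquad\Box(wN)\le-\frac1Cw|\nabla A|^2+C\frac{|\nabla w|^2}w+Cw .
\]
We absorb $w|\nabla A|$ into $\theta w|\nabla A|^2$ by Young's inequality, and use $|\nabla w|\le\theta|\nabla w|^2/w+w/\theta$. Since $\Box(sJ)\ge0$ and $\Box(sw)\ge w$, we get
\[
\Box F\le(C-C_1)\Big(\theta\frac{|\nabla w|^2}w+\frac w\theta\Big)\le0\qquad\text{on }\{F>0\},
\]
provided $C_1$ is large, independently of $\theta$.

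Now $\Box\big(|X-cte_z|^2+(2n+1)t\big)=1$. If $F$ were positive somewhere, then $F$ minus a small multiple of this function would attain a positive maximum with $s>0$, which is impossible. So $F\le0$.

At a given point with $t\ge\delta$, choose $\theta=\theta_0(1-\log w)^{-1/2}$. Together with Lemma \ref{lem-grad} this gives
\[
Y\le3\eta'J+Cw\sqrt{1+\log v}\le3\eta'J+Cwu .
\]
If $|Du|\ge1/2$ and $e=Du/|Du|$, then $-u_{ee}/v^2=vY/|\nabla z|^2$ and $|\nabla z|^2\ge1/5$. Since $vJ=u_t$, \eqref{vertical} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-unique}]
We work in the moving frame and add a constant so that $u_0\ge1$. Let $u$ be the solution given by Proposition \ref{prop-min}. It is a $c$-flow with $u\ge1$, and it lies below every solution which starts above $u_0$. It remains to show that a solution $\bu$ on $\R^n\times[0,T]$ with $\bu(\cdot,0)\le u_0$ satisfies $\bu\le u$.

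Fix $\eta,\delta\in(0,1)$ and let $T'=2T+1$. Let $C$ be the constant in \eqref{vertical}, and put $\Lambda=4C+3$. For $\e_0,\gamma>0$ define
\[
f(x,t)=u\big(x,(1+\eta)t+\delta\big)+\gamma\sqrt{1+|x|^2},\qquad\e=\e_0e^{\Lambda t},\qquad g=\frac f{1-\e f}.
\]
The function $g$ is defined on the bounded set $\Omega=\{\e f<1\}\subset\R^n\times[0,T]$, and it tends to $+\infty$ on the relative boundary of $\Omega$. At $t=0$ we have $g>u(\cdot,\delta)\ge u_0$.

We claim that $g$ is a strict supersolution of \eqref{moving} in $\Omega$ when $\gamma$ is small. Let
\[
a=(1-\e f)^{-2}\ge1,\qquad p=|Df|,\qquad b=\frac{(a^2-1)p^2}{1+a^2p^2},
\]
and let $e$ be a unit vector with $Df=pe$. Note that $0\le b\le1-a^{-2}\le\min(1,4\e f)$. A direct computation gives
\[
g_t=a\big(f_t+\Lambda\e f^2\big),\qquad Qg=aQf-ab\,\frac{f_{ee}}{1+p^2}+\frac{2\e a^{3/2}p^2}{1+a^2p^2}.
\]
The last term is at most $2\e\le2a\e f^2$.

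Below, $u$ and its derivatives are evaluated at time $(1+\eta)t+\delta$, and $o(1)$ denotes terms which tend to zero uniformly on $\Omega$ as $\gamma\to0$. On $\Omega$ we have $u\le1/\e_0$, so $Du$ and $D^2u$ are bounded by Lemma \ref{lem-grad}. Hence $Qf=u_t-c+o(1)$, while $f_t=(1+\eta)u_t$. Applying Proposition \ref{prop-vertical}, in its first case if $p\le1$ and in its second case if $p>1$, we also get
\[
-\frac{f_{ee}}{1+p^2}\le\eta u_t+Cf+o(1).
\]
Combining these facts,
\begin{align*}
\frac{g_t-Qg-c}a&\ge(1-b)\,\eta u_t+c\Big(1-\frac1a\Big)+(\Lambda-4C-2)\,\e f^2-o(1)\\
&\ge\e_0-o(1),
\end{align*}
where we used $u_t\ge0$ and $f\ge1$. This proves the claim.

A strict supersolution cannot touch $\bu$ from above at a first positive time. Hence $\bu<g$ in $\Omega$. Letting $\gamma\to0$ and then $\e_0\to0$, we obtain
\[
\bu(x,t)\le u\big(x,(1+\eta)t+\delta\big)\qquad\text{on }\R^n\times[0,T].
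\]
Finally let $\eta,\delta\to0$. In the original frame, the inequality $u_t\ge0$ becomes $u_t\ge-c$.
\end{proof}

\section{Ancient solutions and Harnack inequality}\label{sec-ancient}

\begin{proof}[Proof of Corollary \ref{cor-ancient}]
Let $u$ solve $u_t=Qu\ge0$ on $\R^n\times(-\infty,T]$. Theorem \ref{thm-convex} with $c=0$, applied from an initial time $t_0<t$, gives
\[
\lambda_1\ge-\eta H-\frac{C(n,\eta)}{\sqrt{t-t_0}} .
\]
Letting $t_0\to-\infty$ and then $\eta\to0$, we find $\lambda_1\ge0$.

Building on \cite{DS}, Bourni, Langford and Lynch \cite[Proposition 3.2]{BLL} proved that every convex ancient MCF has concave arrival time, with no assumption on its curvature. Equivalently,
\[
\frac{\partial H}{\partial t}+2\langle\nabla H,V\rangle+h(V,V)\ge0
\]
for every tangent vector $V$. This is Hamilton's inequality for ancient solutions.
\end{proof}

\end{document}
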